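\documentclass[11pt]{amsart}

\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\allowdisplaybreaks

\title[Boundary regularity for complex Monge--Amp\`ere equations]
{Boundary regularity for complex Monge--Amp\`ere equations
with bounded measurable right-hand sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove boundary regularity for the complex Monge--Amp\`ere equation
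without assuming that the density is continuous. Consider a strongly
pseudoconvex domain $\Omega\Subset\mathbb C^n$ with $C^3$ boundary,
$C^3$ boundary values, and a measurable density between two positive
constants. At distance $r$ from any boundary point, the solution differs
from an affine function by $O(r^2|\log r|^N)$. It belongs to
$W^{2,1+\varepsilon}(\Omega)$, and to $W^{2,p}(\Omega)$ for every finite
$p$ if the density is continuous. These are the complex counterparts of
Savin's boundary growth estimate and global Sobolev estimates. They hold
on any $C^{2,\alpha}$ domain on which the solution lies between two
strictly plurisubharmonic barriers, and the boundary estimate allows the
density to vanish. Kiselman's minimum principle replaces the missing
gradient bound at a logarithmic cost, and a one-sided estimate for second
differences keeps this cost from compounding over the scales.
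A plurisubharmonic extension and an obstacle problem for the Laplacian
then give the Sobolev estimates.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $n\ge2$ and let $\Omega\Subset\mathbb C^n$ be a domain. This paper
concerns the regularity up to the boundary of Bedford--Taylor solutions of
\begin{equation}\label{eq:dirichlet}
 \begin{cases}
  \det(u_{i\bar j})=f&\text{in }\Omega,\\
  u=\varphi&\text{on }\partial\Omega,
 \end{cases}
 \qquad u\in\PSH(\Omega)\cap C^0(\bar\Omega),
\end{equation}
when the density $f\ge0$ is only bounded and measurable.

On strongly pseudoconvex domains, weak solutions go back to
Bedford--Taylor \cite{BT}. They are H\"older continuous for regular
boundary values and $f\in L^p$, $p>1$, by
Guedj--Ko{\l}odziej--Zeriahi \cite{GKZ}. For smooth data with $f>0$,
they are smooth by Caffarelli--Kohn--Nirenberg--Spruck \cite{CKNS},
and Guan \cite{Guan} showed that a subsolution can take the place of
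pseudoconvexity. Recently Li--Wang--Zheng \cite{LWZ} proved the Schauder
estimate on closed K\"ahler manifolds. Huang--Zhang \cite{HZ} then proved
that $u\in C^{2,\alpha}(\bar\Omega)$ when $\Omega$ is strongly
pseudoconvex, $\partial\Omega$ and $\varphi$ are $C^3$, and
$0<f\in C^\alpha(\bar\Omega)$.

The real theory reaches well below H\"older densities. Strictly convex
solutions have interior $W^{2,p}$ estimates for continuous positive $f$,
by Caffarelli \cite{Caf}. For $0<\lambda\le f\le\Lambda$, they have
interior $W^{2,1+\varepsilon}$ estimates, by the work of De Philippis,
Figalli, Savin and Schmidt \cite{DF,DFS,Schmidt}. After the boundary
Schauder estimate of Trudinger--Wang \cite{TW}, Savin \cite{Savin} proved
a localization theorem at the boundary which needs only
$\lambda\le f\le\Lambda$. It shows that the solution separates from its
tangent plane at a boundary point by at most $Cr^2|\log r|^2$, and it
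leads to global $W^{2,p}$ estimates \cite{SavinW}. Lyu \cite{Lyu2,Lyu}
obtained global Sobolev estimates for real Hessian equations.

For the complex equation, Cheng--Xu \cite{CX} proved interior $W^{2,p}$
estimates of perturbative type, and Seyyedali \cite{Sey} proved $W^{2,p}$
estimates on closed K\"ahler manifolds for continuous positive densities.
There are also phenomena with no real analogue. For $n\ge3$, solutions on
closed manifolds with $\lambda\le f\le\Lambda$ need not be Lipschitz, as
shown by Jin--Liu--Zhang \cite{JLZ} and in \cite{Sey}. Wang--Wang
\cite{WW} found a solution with $f=1$ and $\varphi=0$ on a hyperconvex
domain which is not in $W^{2,1}_{\mathrm{loc}}$.

These results leave open whether Savin's boundary estimates have complex
counterparts. We show that the growth estimate and the global Sobolev
estimates do. The role of his quadratic separation hypothesis is played by
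the following condition, where $0<\alpha<1$ and $\partial\Omega$ is of
class $C^{2,\alpha}$:
\begin{equation}\label{eq:barriers}
 \begin{gathered}
 \underline u\le u\le\overline u\ \text{ in }\Omega,\qquad
 \underline u=\overline u\ \text{ on }\partial\Omega,\\
 \text{for some }\underline u,\overline u\in C^{2,\alpha}(\bar\Omega)
 \text{ with }(\underline u_{i\bar j}),(\overline u_{i\bar j})>0
 \text{ on }\bar\Omega.
 \end{gathered}
\end{equation}
No assumption is made on the Levi form. By the \emph{data} we mean
$n,\alpha,\Lambda,\Omega$, the $C^{2,\alpha}$ norms of the two barriers,
and a positive lower bound for their complex Hessians.

The first theorem says that at boundary points the solution is $C^{1,1}$
up to a logarithmic factor.

\begin{theorem}\label{thm:boundary}
Let $\Omega\Subset\mathbb C^n$ have $C^{2,\alpha}$ boundary, and let $f$
be measurable with $0\le f\le\Lambda$. Suppose that $u$ solves
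\eqref{eq:dirichlet} and satisfies \eqref{eq:barriers}. Then for every
$z_0\in\partial\Omega$ there is a real affine function $P_{z_0}$ such that
\begin{equation}\label{eq:main}
 \sup_{\Omega\cap B_r(z_0)}|u-P_{z_0}|\le Cr^2|\log r|^N,
 \qquad 0<r\le\tfrac12.
\end{equation}
Moreover, $|DP_{z_0}-DP_{z_1}|\le Cr|\log r|^N$ whenever
$|z_0-z_1|\le r\le\frac12$. Here $N$ depends only on $n,\alpha$, and $C$
only on the data.
\end{theorem}

The second theorem gives the Sobolev estimates up to the boundary.

\begin{theorem}\label{thm:sobolev}
Under the hypotheses of Theorem~\ref{thm:boundary}, suppose also that
$f\ge\lambda>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $\varepsilon>0$, depending only on $\Lambda/\lambda$, such
that $\|u\|_{W^{2,1+\varepsilon}(\Omega)}\le C$.
\item For $1<p<\infty$ there is $\omega_p>0$, depending only on $p$ and
$\Lambda/\lambda$, with the following property. If
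$f_0\le f\le e^{\omega_p}f_0$ for some $f_0\in C^0(\bar\Omega)$, then
$\|u\|_{W^{2,p}(\Omega)}\le C$.
\end{enumerate}
In particular, if $f\in C^0(\bar\Omega)$, then
$u\in W^{2,p}(\Omega)\cap C^{1,\beta}(\bar\Omega)$ for all $p<\infty$ and
$\beta<1$. The constant $C$ depends on the data and $\lambda$, and in
\textup{(ii)} also on $p$ and the modulus of continuity of $f_0$.
\end{theorem}

The barriers exist in the usual settings for the Dirichlet problem.

\begin{corollary}\label{cor:main}
Let $u$ solve \eqref{eq:dirichlet} with $0<\lambda\le f\le\Lambda$. The
conclusions of Theorems~\ref{thm:boundary} and~\ref{thm:sobolev} hold in
each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Omega$ is strongly pseudoconvex, and $\partial\Omega$ and
$\varphi$ are of class $C^3$.
\item $\Omega$ is strongly pseudoconvex with $C^{2,\alpha}$ boundary, and
$\varphi=0$.
\item $\partial\Omega$ is smooth, and $\varphi$ has a plurisubharmonic
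extension $\underline u\in C^\infty(\bar\Omega)$ with
$\det(\underline u_{i\bar j})\ge\Lambda$.
\end{enumerate}
The data are then determined by $\Omega,\varphi,\lambda,\Lambda$.
\end{corollary}

Case (a) is the setting of \cite{HZ}, with the H\"older condition on $f$
removed. The logarithm in \eqref{eq:main} cannot be omitted, and $p=\infty$
is excluded for continuous $f$, even on the ball with $\varphi=0$; see
Section~\ref{sec:proofs}. We do not determine the best $N$, and we do not
obtain the description of boundary sections contained in \cite{Savin}.
For H\"older continuous solutions, \eqref{eq:main} is a local statement
(Proposition~\ref{prop:local}). Since $f=0$ and Levi-flat boundaries are
allowed, it shows for instance that a H\"older continuous weak geodesic
issuing from a smooth K\"ahler potential has initial velocity in $C^\beta$
for every $\beta<1$.

Two obstacles stand in the way of Theorem~\ref{thm:boundary}. First, the
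arguments of \cite{HZ,Lyu} start from a gradient bound, and none is
available here. Second, the barriers alone give no local modulus of
continuity for the normal derivative, even when $f=0$. An example is given
in Section~\ref{sec:proofs}. Interior continuity must therefore be used at
every scale, although the H\"older norm grows like a power under
rescaling.

We use Kiselman's minimum principle \cite{Kis} to make the estimates
depend only on the logarithm $L$ of this norm. Near a quadric boundary,
a Legendre transform in the logarithm of the smoothing radius converts
H\"older continuity into a Lipschitz bound on a layer of thickness about
$1/L$, up to a small additive error. The transform is due to Kiselman and
Demailly \cite{Dem}, and was used for H\"older estimates on closed
manifolds in \cite{DDG}. We then compare the solution with its images under
the affine automorphisms of the quadric, in the spirit of the second
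difference argument on the ball in \cite{BT}.

Iterating the resulting quadratic approximation would lose a power of $L$
at each step. Instead, we prove a one-sided bound for the tangential second
differences of the normal slope. This makes the errors at different scales
additive. After a single parabolic dilation by a power of $1/L$, their sum
over $L$ dyadic scales is small, and \eqref{eq:main} follows.

For Theorem~\ref{thm:sobolev}, the boundary estimate allows us to extend
$u$ across $\partial\Omega$ as a plurisubharmonic function with no mass on
$\partial\Omega$. We compare the extension with its least majorant whose
complex Hessian has trace at most $K$. This is the partial balayage of
Gustafsson--Sakai \cite{GS}, which has also been used for weak-type
inequalities \cite{SS}. The majorant almost inherits the lower bound for
the determinant, and one integration by parts gives a reverse inequality
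for the distribution of the Laplacian. The function $x-1-\log x$ of the
relative eigenvalues, used in this step, also appears in \cite{Sey}.
Level set arguments of a related kind are found in \cite{DFS,Lyu}.

Section~\ref{sec:models} sets up the model domains and the comparison
lemmas. The boundary estimate is proved in Section~\ref{sec:boundary}, and
the integral Hessian estimates in Section~\ref{sec:hessian}.
Section~\ref{sec:proofs} deduces the main results and gives the examples.

\section{Model domains and auxiliary estimates}\label{sec:models}

In this section, we prove a global H\"older bound and three comparison
lemmas on domains bounded by quadrics.

Write $z=(z',z_n)$, $z_n=x_n+iy_n$, and
$d(z)=\operatorname{dist}(z,\partial\Omega)$. Real derivatives are denoted
by $D$, and $\Delta v=4\sum_iv_{i\bar i}$. The Bedford--Taylor measure
$\MA(v)$ is normalized to have density $\det(v_{i\bar j})$ for smooth $v$,
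and we identify absolutely continuous measures with their densities. Fix a
smooth radial probability density $\chi$ supported in $B_1$, and put
$\chi_s=s^{-2n}\chi(\cdot/s)$, $v_s=v*\chi_s$ and $v_{s,s}=v_s*\chi_s$.
All plurisubharmonic (PSH) functions below are continuous. We use the
following known facts.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item If $w\le v$ on the boundary of a bounded open set and
$\MA(w)\ge\MA(v)$ inside, then $w\le v$. The operator $\MA$ is
superadditive, is weakly continuous under locally uniform convergence, and
satisfies $\int_{B_r}\MA(v)\le C_n\sup_{B_{2r}}|v|^n$. See \cite{BT,BT82}.
\item If $\MA(v)\ge F$ with $0\le F\in L^1$, then
$\det((v_s)_{i\bar j})^{1/n}\ge F^{1/n}*\chi_s$. See \cite{GLZ}.
\item For a measurable subset $E$ of a fixed ball, there is a PSH function
$\phi$ on the ball with $\MA(\phi)=\mathbf1_E$ and
$-C|E|^{1/(2n)}\le\phi\le0$. See \cite{CP}.
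\item If $W(z,\zeta)$ is PSH on $U\times\{a<\operatorname{Re}\zeta<b\}$,
bounded, and independent of $\operatorname{Im}\zeta$, then
$\inf_\zeta W(z,\zeta)$ is plurisubharmonic on $U$. See \cite{Kis}.
\end{enumerate}

Let $S\subset B_R$ be open, and suppose that $\MA(v)\le\delta^n$ in $S$.
Applying (F1) to $w+\delta(|z|^2-R^2)$, we get, for PSH $w$,
\begin{equation}\label{eq:almost-maximal}
 w\le v\ \text{ on }\partial S\quad\Longrightarrow\quad
 w\le v+\delta R^2\ \text{ in }S.
\end{equation}
For PSH $v$ we have $v\le v_r\le v_{2r}$ and
$v_{r,r}-v_{2r,2r}=(v_r-v_{2r})*(\chi_r+\chi_{2r})$. Hence
\begin{equation}\label{eq:telescope}
 |D^k(v_{r,r}-v_{2r,2r})(z)|\le Cr^{-k}\sup_{B_{2r}(z)}(v_{2r}-v),
 \qquad k=1,2.
\end{equation}

\subsection{H\"older continuity}

Any positive H\"older exponent will suffice for our purposes. The proof
follows the scheme of \cite{GKZ} and does not use pseudoconvexity.

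\begin{lemma}\label{lem:holder}
Under the hypotheses of Theorem~\ref{thm:boundary},
$\|u\|_{C^a(\bar\Omega)}\le C$ with $a=1/(4n)$, where $C$ depends only on
the data.
\end{lemma}

\begin{proof}
By \eqref{eq:barriers}, $|u-\overline u|\le Cd$. Thus $u_s-u\le Cs$ where
$s<d\le2s$. With $\Omega_s=\{d>s\}$, we also have
\[
 \int_{\Omega_s}(u_s-u)
 =\int u\,(\mathbf1_{\Omega_s}*\chi_s-\mathbf1_{\Omega_s})\le Cs.
\]
For small $s$, the open set $E=\{z\in\Omega_s:u_s-u>\sqrt s\}$ is
therefore relatively compact in $\Omega_s$, and $|E|\le C\sqrt s$. Take
$\phi$ from (F3). By (F1), $u_s-\sqrt s+\Lambda^{1/n}\phi\le u$ in $E$.
Consequently $0\le u_s-u\le Cs^a$ in $\Omega_s$, and after increasing $C$
this holds for all $s$.

If $d(z)\ge8s$, choose $r=2^js$ with $d(z)/16<r\le d(z)/8$. The barriers
give $|Du_{r,r}(z)|\le C$. Summing \eqref{eq:telescope} over the
intermediate radii, we obtain $|Du_{s,s}(z)|\le Cs^{a-1}$. Also
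$|u_{s,s}(z)-u(z)|\le Cs^a$. This proves $|u(z)-u(\tilde z)|\le Cs^a$ when
$|z-\tilde z|=s$ and $d(z)\ge9s$. If $d(z)<9s$, the same bound follows from
the barriers.
\end{proof}

\subsection{Quadric boundaries and barriers}

Fix $0<\mu<1$, and let $\cA,\cB$ be Hermitian forms on $\mathbb C^{n-1}$.
We use the real coordinates
\[
 \xi=(z',y_n),\qquad t=x_n-\cB(z'),
\]
and the boxes $Q(\ell,h)=\{|\xi|\le\ell,\ h\le t\le\ell\}$. The
\emph{bottom} of such a box is its intersection with $\{t=h\}$. For a
function $v$ on a subset of $\{t>0\}$, define $g$ and the \emph{slope}
$\gamma$ by
\[
 v=\cA(z')+g,\qquad g=\gamma t.
\]
We call $v$ \emph{admissible} on a set if it is continuous there, PSH in
the interior, and
\begin{equation}\label{eq:admissible}
 \|\cB\|\le\mu^{-1},\qquad|\gamma|\le\mu^{-1},\qquad
 \mu I\le\cA-\gamma\cB\le\mu^{-1}I
\end{equation}
at every point of the set. Until the end of
Subsection~\ref{sec:iteration}, the constants $c,C$ depend only on $n$ and
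$\mu$.

For $\eta=(b,\tau)\in\mathbb C^{n-1}\times\mathbb R$, let
\[
 T_\eta z=\bigl(z'+b,\ z_n+i\tau+2\cB(z',b)+\cB(b)\bigr),
\]
where $\cB(z',b)$ is linear in $z'$. This map is complex affine with
Jacobian one. It preserves $t$ and sends $\xi$ to
$\xi+\eta+(0,2\operatorname{Im}\cB(z',b))$. In particular,
\begin{equation}\label{eq:translations}
 T_\eta(\xi,t)=(\xi+\eta,t)\ \text{ if }\xi\in\mathbb R\eta,\qquad
 T_\eta Q(\ell,h)\subset Q(\ell+C|\eta|,h)\ \text{ if }\ell\le1.
\end{equation}
Two points $(\xi,t),(\tilde\xi,t)$ of $Q(1,0)$ are related by some $T_\eta$
with $|\eta|\le C|\xi-\tilde\xi|$. The function
$v^\eta=\cA(z')+g\circ T_\eta$ differs from $v\circ T_\eta$ by an affine
function. It is therefore admissible where defined, with the same upper
bound for its Monge--Amp\`ere density.

For $0<\sigma\le1$, set
\[
 \Theta_\sigma=(1+2\mu^{-2})|z'|^2-\operatorname{Re}z_n^2+2\sigma t.
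\]
Since $x_n^2\le2t^2+2\cB(z')^2$, we have
\begin{equation}\label{eq:theta}
 \Theta_\sigma\ge|\xi|^2\ \text{ if }|\xi|\le1,\ 0\le t\le\sigma;\qquad
 \Theta_\sigma\le2\sigma t\ \text{ if }\xi=0.
\end{equation}
Computing the complex Hessian, we find $\nu\in(0,1/8]$, depending only on
$\mu$, such that
\begin{equation}\label{eq:psh-barrier}
 \cA(z')+(m-\epsilon)t-\nu\Theta_\sigma\ \text{ is PSH if }\
 \cA-m\cB\ge\mu I,\quad0\le\epsilon\le\nu.
\end{equation}

The first lemma shows that an excess of a PSH function over $v$ decays
linearly toward the bottom.

\begin{lemma}\label{lem:decay}
Let $0<h<\ell\le1$, and let $v$ be admissible on $Q(\ell,h)$ with
$\MA(v)\le\delta^n$. Let $w$ be continuous on $Q(\ell,h)$ and PSH inside.
Suppose that $w\le v+a$ on the bottom and $w\le v+a+b$ on $Q(\ell,h)$,
where $0\le b\le c\ell^2$. Then
\[
 w\le v+a+C(b\ell^{-2}t+\delta)\quad\text{on }Q(c\ell,h).
\]
\end{lemma}

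\begin{proof}
By \eqref{eq:translations}, it suffices to prove the estimate on the axis
$\{\xi=0\}$, using the hypotheses on $Q(\ell/2,h)$ only. Let $m$ be the
minimum of $\gamma$ on this box, and put
$\psi=\cA(z')+(m-\nu)t-\nu\Theta_1$. Then $\psi$ is PSH and
$v-\psi\ge\nu(t+|\xi|^2)$. On the axis, $v-\psi\le Ct$. Let
$\theta=4b/(\nu\ell^2)\le1/2$. On the whole boundary of $Q(\ell/2,h)$,
\[
 (1-\theta)(w-a)+\theta\psi\le v.
\]
Indeed, on the bottom both $w-a$ and $\psi$ are at most $v$, and on the
rest of the boundary $\theta(v-\psi)\ge b$. By \eqref{eq:almost-maximal},
$(1-\theta)(w-a-v)\le\theta(v-\psi)+C\delta$, which gives the assertion.
\end{proof}

The second lemma compares $g$ with a linear function of $t$ on a slab.

\begin{lemma}\label{lem:slab}
Let $S=\{|\xi|\le\ell,\ h\le t\le\sigma\}$, where
$0<h<\sigma\le\ell\le1$. Let $v$ be admissible on $S$ with
$\MA(v)\le\delta^n$. Suppose that $\cA-m\cB\ge\mu I$,
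$0\le\epsilon\le\nu$, and
\[
 |g-mt|\le\epsilon t+\nu|\xi|^2+b\quad\text{on }\partial S.
\]
Then $|g(0,t)-mt|\le(\epsilon+2\nu\sigma)t+b+C\delta\ell^2$ for
$h\le t\le\sigma$.
\end{lemma}

\begin{proof}
The PSH function $\cA(z')+(m-\epsilon)t-\nu\Theta_\sigma-b$ is at most $v$
on $\partial S$. The lower bound follows from \eqref{eq:almost-maximal} and
\eqref{eq:theta}. On the rectangle $S\cap\{z'=0\}$, the function $g=v$ is
subharmonic in $z_n$, while $(m+\epsilon)t+\nu\Theta_\sigma+b$ is harmonic.
The maximum principle gives the upper bound.
\end{proof}

\subsection{Regularization near the boundary}

We now bring in the continuity of $v$. Let $L\ge1$ and
$e^{-L}<\delta<1$, and assume that
\begin{equation}\label{eq:standing}
 \begin{gathered}
 v\text{ is admissible on }Q(1,\delta),\qquad\MA(v)\le\delta^n,\\
 |v(z)-v(\tilde z)|\le\delta\quad\text{whenever }|z-\tilde z|\le e^{-L}.
 \end{gathered}
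\end{equation}
Fix $C_1\ge4$ such that, for $z\in Q(1/2,0)$, both $\xi$ and $t$ differ on
$\bar B_{t(z)/C_1}(z)$ from their values at $z$ by at most $t(z)/2$. In the
next lemma, $v^{[s]}(z)$ stands either for $\max_{\bar B_s(z)}v$ throughout
or for $v_s(z)$ throughout.

\begin{lemma}\label{lem:kiselman}
Assume \eqref{eq:standing}. Let $\ell\le1/2$, $s\ge\delta$ and
$\delta\le a\le c\ell^2/L$. If $v^{[s]}\le v+a$ on the bottom of
$Q(\ell,C_1s)$, then
\[
 v^{[cs]}\le v+Ca\quad\text{on }Q(c\ell^2/L,C_1s).
\]
\end{lemma}

\begin{proof}
We may assume $C_1s<\ell$. The function $v^{[r]}$ is nondecreasing in $r$
and is at least $v$. Moreover, $v^{[|e^\zeta|]}(z)$ is PSH in $(z,\zeta)$,
since it is a maximum or an average of the functions $v(z+e^\zeta b)$,
$|b|\le1$. By (F4), the continuous function
\[
 w=\min_{e^{-L}\le r\le s}\bigl\{v^{[r]}+a\log(s/r)\bigr\}
\]
is PSH in the interior of $Q(\ell,C_1s)$. The choice $r=s$ gives
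$w\le v+a$ on the bottom. The choice $r=e^{-L}$ gives $w\le v+a+aL$
everywhere. Lemma~\ref{lem:decay} with $b=aL$ yields $w\le v+Ca$ on
$Q(c\ell^2/L,C_1s)$. At a point of this box, a minimizing radius $r$
satisfies
\[
 (v^{[r]}-v)+a\log(s/r)\le Ca.
\]
Both terms are nonnegative. Hence $r\ge e^{-C}s$ and $v^{[r]}\le v+Ca$,
and monotonicity in $r$ finishes the proof.
\end{proof}

\section{Slope and boundary estimates}\label{sec:boundary}

In this section, we estimate first and second differences of the slope at
one scale. We then iterate these estimates and apply the result at a
boundary point. The parameter $L$ is always large in terms of $n$ and
$\mu$, and
\[
 M=L^{100}.
\]

\subsection{Differences of the slope}

The following proposition contains the estimates at one scale. The
particular powers of $L$ in its proof have no significance.

\begin{proposition}\label{prop:one-scale}
Assume \eqref{eq:standing} with $e^{-L}<\delta\le M^{-2}$. Let $z=(\xi,t)$
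and $\tilde z=(\tilde\xi,\tilde t)$ belong to $Q(1/M,\sqrt\delta)$, and let
$|\eta|\le1/M$. Then
\begin{align}
 |\gamma(z)-\gamma(\tilde z)|&\le M(|\xi-\tilde\xi|+t+\tilde t),
 \label{eq:first}\\
 \gamma(T_\eta z)+\gamma(T_{-\eta}z)-2\gamma(z)&\le M(|\eta|^2+\delta/t).
 \label{eq:second}
\end{align}
\end{proposition}

\begin{proof}
We begin with tangential differences. Since $|g|\le Ct$,
Lemma~\ref{lem:kiselman} applies to the maxima with $\ell=1/2$, $s=\delta$
and $a=C\delta$. Thus $v$ changes by at most $C\delta$ between points of
$Q(c/L,C_1\delta)$ at distance at most $c\delta$. The curve
$x\mapsto T_{x\eta}z$, $0\le x\le1$, lies in a level set of $t$ and has
length at most $C|\eta|$. Subdividing it, we get
\[
 |g(T_\eta z)-g(z)|\le C(|\eta|+\delta),\qquad
 z\in Q(L^{-2},\delta),\quad|\eta|\le L^{-2}.
\]
For $t\le C_1\delta$, this bound follows directly from $|g|\le Ct$. If
$|\eta|\le L^{-5}$, we can apply Lemma~\ref{lem:decay} to $w=v^\eta$ with
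$\ell=L^{-2}$, $h=\delta$, $a=C\delta$ and $b=C(|\eta|+\delta)$. It follows
that
\begin{equation}\label{eq:tangential}
 |g(\xi,t)-g(\tilde\xi,t)|\le L^5|\xi-\tilde\xi|\,t+C\delta
 \quad\text{on }Q(L^{-6},\delta).
\end{equation}

Next let $(\xi_0,\sigma)\in Q(L^{-15},\delta)$ with $\sigma>\delta$, and
put $m=\gamma(\xi_0,\sigma)$. We apply Lemma~\ref{lem:slab} to $v^{\xi_0}$
with $\ell=L^{-7}$ and $h=\delta$. On the bottom of the slab,
$|g\circ T_{\xi_0}-mt|\le C\delta$. On its side, this quantity is at most
$C\sigma\le\nu\ell^2$. On its top, \eqref{eq:tangential} bounds it by
\[
 CL^5|\xi|\sigma+C\delta\le\nu|\xi|^2+CL^{10}\sigma^2+C\delta.
\]
We may therefore take $\epsilon=CL^{10}\sigma\le\nu$ and $b=C\delta$.
Combining the conclusion with \eqref{eq:tangential}, we obtain
\begin{equation}\label{eq:normal}
 |g(\xi,t)-\gamma(\xi_0,\sigma)t|\le L^{11}(|\xi-\xi_0|+\sigma)t+C\delta
\end{equation}
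for $(\xi,t),(\xi_0,\sigma)\in Q(L^{-15},\delta)$ with $t\le\sigma$.
Division by $t\ge\sqrt\delta$ proves \eqref{eq:first}.

We turn to second differences. Put $s_0=\sqrt\delta$. Taking
$\sigma=2t(z)$ in \eqref{eq:normal}, and noting that $\cA(z')+mt$ has
bounded Hessian, we find
\begin{equation}\label{eq:affine}
 \inf_{P\text{ affine}}\ \sup_{B_{t(z)/C_1}(z)}|v-P|\le CL^{11}t(z)^2,
 \qquad z\in Q(L^{-16},C_1s_0).
\end{equation}
For $s_0\le s\le L^{-34}$, it follows that $v_s-v\le L^{12}s^2$ on the
bottom of $Q(L^{-16},C_1s)$. We use Lemma~\ref{lem:kiselman} again, now for
the convolutions, with $\ell=L^{-16}$ and $a=L^{12}s^2$. After renaming
$cs$ as $s$, it gives
\begin{equation}\label{eq:laplacian}
 0\le v_s(z)-v(z)\le L^{13}s^2,\qquad
 z\in Q(L^{-34},\delta),\quad s_0\le s\le c\,t(z).
\end{equation}

Let $\tilde v=v_{s_0,s_0}$ and $z\in Q(L^{-35},C_2s_0)$, with $C_2$ a large
constant. Choose $r=2^js_0$ comparable to a small fixed multiple of $t(z)$.
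Then $j\le L$. By \eqref{eq:affine} and $|g|\le Ct$, the first two
derivatives of $v_{r,r}$ at $z$ are bounded by $CL^{11}$. Summing
\eqref{eq:telescope} with the help of \eqref{eq:laplacian}, we obtain
\[
 |D\tilde v|+|D^2\tilde v|\le CL^{14},\qquad
 |\tilde v-v|\le2L^{13}\delta\qquad\text{on }Q(L^{-35},C_2s_0).
\]
Taylor's formula along the curve $x\mapsto T_{x\eta}z$, whose velocity and
acceleration are $O(|\eta|)$ and $O(|\eta|^2)$, now gives
\[
 |g(T_\eta z)+g(T_{-\eta}z)-2g(z)|\le L^{15}(|\eta|^2+\delta)
\]
for $z\in Q(L^{-36},C_2s_0)$ and $|\eta|\le1/M$. By \eqref{eq:tangential},
this also holds for $\delta\le t\le C_2s_0$. Finally, apply
Lemma~\ref{lem:decay} to $w=(v^\eta+v^{-\eta})/2$ with
\[
 \ell=L^{-36},\qquad h=\delta,\qquad a=C\delta,\qquad
 b=L^{15}(|\eta|^2+\delta)\le c\ell^2.
\]
We get $w-v\le CL^{87}(|\eta|^2+\delta)t+C\delta$, which implies
\eqref{eq:second}.
\end{proof}

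\subsection{Iteration over the scales}\label{sec:iteration}

We will show that an almost constant slope persists down to exponentially
small scales. For $\tau>0$, write
\[
 \cR_\tau=\{|\xi|\le1,\ 0<t\le1,\ t\ge\tau|\xi|^2\}.
\]

\begin{proposition}\label{prop:iteration}
Let $\delta=M^{-8}$ and $e^{-L/2}\le r_*\le1$. Suppose that $v$ is
admissible on $\cR_{\delta^4}$, and that
\begin{equation}\label{eq:iteration-data}
 \begin{gathered}
 \MA(v)\le\delta^{2n},\qquad\osc_{Q(1,\delta^4)}\gamma\le\delta/2,\\
 |v(z)-v(\tilde z)|\le\delta^2r_*^2
 \quad\text{whenever }|z-\tilde z|\le e^{-L}.
 \end{gathered}
\end{equation}
Then for every $r\in[r_*,1]$ there is a value $m_r$ of $\gamma$ such that
\begin{equation}\label{eq:flat}
 |g-m_rt|\le\frac r2(t+\delta r)\quad\text{on }Q(r,\delta^2r^2).
\end{equation}
\end{proposition}

\begin{proof}
For $r\ge\delta$, the oscillation bound gives \eqref{eq:flat}. By induction
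on dyadic intervals, we may fix $r\in[r_*,\delta)$ and assume
\eqref{eq:flat} at all scales $\varrho\in[2r,1]$. For such $\varrho$,
consider
\[
 \hat v(z)=\varrho^{-2}v(\varrho z)-\varrho^{-1}m_\varrho x_n,\qquad
 \hat\cA=\cA-m_\varrho\cB,\qquad\hat\cB=\varrho\cB.
\]
The coordinates $(\xi,t)$ scale linearly, and the new slope is
$\hat\gamma(z)=(\gamma(\varrho z)-m_\varrho)/\varrho$. On $Q(1,\delta)$ we
have $|\hat\gamma|\le1$ and $\hat\cA-\hat\gamma\hat\cB=\cA-\gamma\cB$.
Over distances at most $e^{-L}$, the function $\hat v$ changes by at most
$\delta^2+Ce^{-L/2}\le\delta$. Thus $\hat v$ satisfies \eqref{eq:standing}
with the same $\mu$.

Let $r\le s\le M^{-2}$ and take $\varrho=M^2s$. Scaling back,
Proposition~\ref{prop:one-scale} applies on $Q(Ms,M^{-2}s)$. For
$|\xi|\le Ms$ and $|\eta|=s$, it gives
\begin{alignat}{2}
 |\gamma(\xi,t)-\gamma(\xi,\tilde t)|&\le4s/M
 &\quad&\text{if }t,\tilde t\in[M^{-2}s,2M^{-2}s],\label{eq:height}\\
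 \gamma(\xi+\eta,t)+\gamma(\xi-\eta,t)-2\gamma(\xi,t)&\le2s/M
 &&\text{if }\xi\in\mathbb R\eta,\ t\in[M^{-2}s,s].\label{eq:concave}
\end{alignat}
Here we used \eqref{eq:translations}, and the fact that the right-hand side
of \eqref{eq:second} becomes $M(s^2/\varrho+\delta\varrho^2/t)$.

Fix a unit vector $e\in\mathbb C^{n-1}\times\mathbb R$ and real numbers
$s_1,x_0$ with $r\le s_1\le M^{-2}$ and $|x_0|\le2s_1$. Set
\[
 t_s=\max\{r,M^{-2}s\},\qquad
 S(s)=\frac{\gamma((x_0+s)e,t_s)-\gamma(x_0e,t_s)}s.
\]
For $s_1\le s\le M^{-2}$, inequality \eqref{eq:concave} at $\xi=(x_0+s)e$
gives
\[
 S(s)\ge\frac{\gamma((x_0+2s)e,t_s)-\gamma(x_0e,t_s)}{2s}-\frac1M
 \ge S(2s)-\frac5M.
\]
In the last step, either $t_{2s}=t_s$ or \eqref{eq:height} applies to these
two heights. After at most $L$ doublings we reach $s\in(M^{-2},2M^{-2}]$,
where $|S(s)|\le\delta M^2$ by \eqref{eq:iteration-data}. Therefore
\begin{equation}\label{eq:slope}
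 S(s_1)\ge-6L/M.
\end{equation}

Choose a constant $J\ge4/\nu$ so large that
$T_{\xi_0}Q(Jr,h)\subset Q(2Jr,h)$ for $|\xi_0|\le r$. Given $|x|\le2Jr$,
let $s_1=4Jr-x\in[2Jr,6Jr]$. Then $t_{s_1}=r$. We use \eqref{eq:slope}
once with $(e,x_0)=(e,x)$ and once with $(-e,-4Jr)$, and obtain
\[
 |\gamma(xe,r)-\gamma(4Jre,r)|\le36JLr/M.
\]
Comparing with the case $x=0$ and setting $m_r=\gamma(0,r)$, we conclude
that
\begin{equation}\label{eq:top}
 |\gamma(\xi,r)-m_r|\le r/4\qquad\text{for }|\xi|\le2Jr.
\end{equation}

It remains to pass from the height $r$ to smaller heights. Let
$h=\delta^2(2Jr)^2$. By \eqref{eq:flat} at the scale $2Jr$, we have
$|g-m_{2Jr}t|\le2Jr^2$ on $Q(2Jr,h)\cap\{t\le r\}$. Evaluation at $(0,r)$
gives $|m_r-m_{2Jr}|\le2Jr$. On the same set, therefore,
\begin{equation}\label{eq:side}
 |g-m_rt|\le4Jr^2\le\nu(Jr)^2.
\end{equation}
For $|\xi_0|\le r$, apply Lemma~\ref{lem:slab} to $v^{\xi_0}$ with
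$\ell=Jr$, $\sigma=r$, $m=m_r$, $\epsilon=r/4$, $b=2h/\mu$, and with
$\delta^2$ in place of $\delta$. Its hypothesis holds on the top by
\eqref{eq:top}, on the side by \eqref{eq:side}, and on the bottom by
\eqref{eq:admissible}. Since $\nu\le1/8$, we get
\[
 |g(\xi_0,t)-m_rt|\le rt/2+C\delta^2r^2,\qquad h\le t\le r.
\]
For $\delta^2r^2\le t\le h$, this follows from \eqref{eq:admissible}. As
$C\delta\le1/2$, we have proved \eqref{eq:flat}.
\end{proof}

\subsection{The pointwise boundary estimate}

A parabolic dilation reduces the equation near a boundary point to
Proposition~\ref{prop:iteration}. The argument uses only local information.

\begin{proposition}\label{prop:local}
Let $z_0\in\partial\Omega$, and let $\partial\Omega$ be of class
$C^{2,\alpha}$ in $B_{r_0}(z_0)$. Suppose that
$u\in C^a(\bar\Omega\cap B_{r_0}(z_0))$, $0<a<1$, is PSH with
$\MA(u)\le\Lambda$, and that \eqref{eq:barriers} holds in $B_{r_0}(z_0)$.
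Then \eqref{eq:main} holds at $z_0$ for $r\le\min\{r_0,1/2\}$, with
$N=N(n,\alpha)$. The constant $C$ depends only on the local data, $r_0$,
$a$ and $\|u\|_{C^a}$.
\end{proposition}

\begin{proof}
Put $\mathcal E(z)=|z'|^{2+\alpha}+|z_n||z|$. We make a rigid complex
change of coordinates, followed by $z_n\mapsto z_n-q(z')$ with $q$ a
holomorphic quadratic form. We may then assume that $z_0=0$ and that
$\Omega$ has a defining function
\[
 \rho=-x_n+\cB(z')+O(\mathcal E)=-t+O(\mathcal E).
\]
After subtracting a pluriharmonic polynomial from $u$ and both barriers, we
have $\overline u=\cA(z')+O(\mathcal E)$ with $\cA>0$. These operations
preserve the density bound and the conclusion. Write
$D\underline u(0)=\beta D\rho(0)$, where $\beta\ge0$. The function
$\underline u-\overline u-\beta\rho$ vanishes on $\partial\Omega$ and has
zero gradient at $0$. Its Hessian at $0$ therefore vanishes on the tangent
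hyperplane, so the function is $O(\mathcal E)$. Consequently
\begin{equation}\label{eq:normal-form}
 -\beta t-C\mathcal E\le u-\cA(z')\le C\mathcal E,\qquad
 \cA\ge cI,\qquad\cA+\beta\cB\ge cI.
\end{equation}

Let $U_R(z)=R^{-2}u(Rz',R^2z_n)$. This dilation preserves $\cA$ and $\cB$,
and $\MA(U_R)\le\Lambda R^2$. On bounded sets, the errors in the defining
function and in \eqref{eq:normal-form} become $O(R^\alpha|z|^2)$. For large
$L$, set
\[
 \delta=M^{-8},\qquad\tau=\delta^{16},\qquad R_0=\tau^{n/\alpha},\qquad
 R_1=\delta^2R_0,\qquad r_*=e^{-aL/4}.
\]
Thus $R_1^{-2}=L^N$ with $N=N(n,\alpha)$. Let $R\in\{R_0,R_1\}$. On
$\cR_\tau$ we have $R^\alpha|z|^2\le C\tau t$. Hence $\cR_\tau$ lies in the
dilated domain, and the slope of $U_R$ takes values in
$[-\beta-C\tau,C\tau]$ there. By \eqref{eq:normal-form}, $U_R$ is
admissible on $\cR_\tau$, with $\mu$ depending only on the data. Moreover,
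$\MA(U_R)\le\tau^n$, and
\[
 |U_R(z)-U_R(\tilde z)|\le CL^Ne^{-aL}\le\tau r_*^2
 \quad\text{if }|z-\tilde z|\le e^{-L}.
\]

Proposition~\ref{prop:one-scale} applies to $U_{R_0}$ with $\tau$ in place
of $\delta$. By \eqref{eq:first}, the slope of $U_{R_0}$ has oscillation at
most $4M\delta^2\le\delta/2$ on $Q(\delta^2,\delta^8)$. The slope of
$U_{R_1}$ is its composition with $z\mapsto(\delta^2z',\delta^4z_n)$, which
maps $Q(1,\delta^4)$ into this box. So $v=U_{R_1}$ satisfies the hypotheses
of Proposition~\ref{prop:iteration}.

With $m=m_{r_*}$, we obtain $|v-mx_n|\le Cr_*^2$ on
$Q(r_*,\delta^2r_*^2)$. The other points of the dilated domain in
$B_{cr_*}$ satisfy $|t|\le r_*^2$, and the same bound holds at them by
\eqref{eq:normal-form}. Put $r=cR_1^2r_*$ and write $m(r)$ for $m$. Undoing
the dilation gives
\[
 \sup_{\Omega\cap B_r}|u-m(r)x_n|\le CR_1^2r_*^2\le Cr^2L^N
 \le Cr^2|\log r|^N.
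\]
As $L$ varies, $r$ takes all sufficiently small positive values. It follows
that $|m(r)-m(r')|\le Cr|\log r|^N$ for $r/2\le r'\le r$. Summing over
dyadic radii, we find a limit $m(0)$ with $|m(r)-m(0)|\le Cr|\log r|^N$.
This proves \eqref{eq:main} for small $r$, and the remaining radii are
covered by increasing $C$.
\end{proof}

\section{Integral Hessian estimates}\label{sec:hessian}

In this section, we extend the solution across the boundary and estimate
the distribution function of its Laplacian. We assume the hypotheses of
Theorem~\ref{thm:boundary}.

By Lemma~\ref{lem:holder} and Proposition~\ref{prop:local},
\eqref{eq:main} holds uniformly in $z_0\in\partial\Omega$. If
$|z_0-z_1|\le r$ with $r$ small, we compare $P_{z_0}$ and $P_{z_1}$ on a
ball of radius $cr$ contained in $\Omega\cap B_r(z_0)$, and get
\begin{equation}\label{eq:gradient-modulus}
 |DP_{z_0}-DP_{z_1}|\le Cr|\log r|^N.
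\end{equation}
Fix a defining function $\rho\in C^{2,\alpha}(\mathbb C^n)$ with
$\Omega=\{\rho<0\}$, $\partial\Omega=\{\rho=0\}$, and $\rho=1$ outside a
large ball.

\subsection{Extension across the boundary}

Since the boundary gradient is H\"older continuous with every exponent less
than one, we can match it from outside with an arbitrarily mild singularity
of the Hessian.

\begin{lemma}\label{lem:extension}
Let $0<\kappa\le1/(2n)$. There are $\rho_0>0$ and a PSH function $v$ on
$\Omega'=\{\rho<\rho_0\}$ such that $v=u$ in $\Omega$, $|v|\le C$, and
$\MA(v)$ has a density $F\in L^1(\Omega')$. On $\{0<\rho<\rho_0\}$, the
function $v$ is of class $C^2$ and
\begin{equation}\label{eq:outside}
 |D^2v|\le C\rho^{-\kappa},\qquad\Lambda\le F\le C\rho^{-1/2}.
\end{equation}
The constants depend only on $\kappa$ and the data.
\end{lemma}

\begin{proof}
Let $\Phi$ be a $C^{2,\alpha}$ extension of $\overline u$. By
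\eqref{eq:barriers}, $DP_{z_0}$ lies on the segment between
$D\overline u(z_0)$ and $D\underline u(z_0)$. We can thus write
$DP_{z_0}=D\Phi(z_0)+b(z_0)D\rho(z_0)$. On the complex tangent space at
$z_0$, the form $(\Phi_{i\bar j}+b\rho_{i\bar j})$ is a convex combination
of the complex Hessians of the two barriers. It is therefore uniformly
positive there.

Let $\beta=1-\kappa/2$. By \eqref{eq:gradient-modulus}, $b$ extends to a
function in $C^\beta(\mathbb C^n)$. The mollification $b_r(z)$ satisfies
$|b_r-b|\le Cr^\beta$, and its derivatives of order $k=1,2$ in $(z,r)$ are
$O(r^{\beta-k})$. For $H(z,\tau)=\tau\,b_{\tau^\beta}(z)$, this gives
\begin{equation}\label{eq:H}
 \begin{gathered}
 H_\tau=b+O(\tau^{\beta^2}),\qquad D_z^2H=O(\tau^{(1-\beta)^2}),\\
 D_zH_\tau=O(\tau^{-\beta\kappa/2})=o(\tau^{-\kappa/2}),\qquad
 H_{\tau\tau}=O(\tau^{\beta^2-1})=o(\tau^{-\kappa})
 \end{gathered}
\end{equation}
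as $\tau\downarrow0$. Outside $\bar\Omega$, define
\[
 v=\Phi+H(z,\rho)+\rho^{2-\kappa}.
\]
The chain rule gives $|D^2v|\le C\rho^{-\kappa}$. For a unit vector
$\zeta\in\mathbb C^n$ and $X=|\sum_i\rho_i\zeta_i|$, it also gives
\[
 \sum_{i,j}v_{i\bar j}\zeta_i\bar\zeta_j
 =\sum_{i,j}(\Phi_{i\bar j}+b\rho_{i\bar j})\zeta_i\bar\zeta_j+o(1)
 +o(\rho^{-\kappa/2})X
 +\bigl((2-\kappa)(1-\kappa)+o(1)\bigr)\rho^{-\kappa}X^2.
\]
The first sum on the right is at least $c-CX^2$ near $\partial\Omega$. For
small $\rho_0$, the whole expression is therefore at least
$c(1+\rho^{-\kappa}X^2)$. Hence
$c\rho^{-\kappa}\le\det(v_{i\bar j})\le C\rho^{-n\kappa}$, and
\eqref{eq:outside} follows after decreasing $\rho_0$.

By \eqref{eq:main} and $\beta^2\ge1-\kappa$, on both sides of the boundary
we have
\begin{equation}\label{eq:matching}
 |v-P_{z_0}|\le C|z-z_0|^{2-\kappa},\qquad z_0\in\partial\Omega.
\end{equation}
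Cover $\partial\Omega$ by $O(s^{1-2n})$ balls of radius $s$ centered on it.
A nonnegative test function splits into a nonnegative part supported away
from $\partial\Omega$ and pieces supported in the doubled balls, with
second derivatives $O(s^{-2})$. By \eqref{eq:matching}, these pieces
contribute $O(s^{1-\kappa})$ in total to the pairing with the distribution
$v_{i\bar j}$. Letting $s\downarrow0$ shows that $v$ is PSH in $\Omega'$.
Finally, (F1) applied to $v-P_{z_0}$ bounds the mass of $\MA(v)$ on
$\partial\Omega$ by $Cs^{1-2n}s^{n(2-\kappa)}\le Cs^{1/2}$. So this mass is
zero.
\end{proof}

\subsection{An obstacle problem for the Laplacian}

Assume now that $f\ge\lambda>0$, and that for some $\omega>0$ and
$f_0\in C^0(\bar\Omega)$,
\begin{equation}\label{eq:oscillation}
 f_0\le f\le e^\omega f_0.
\end{equation}
Set $\psi(y)=y^{-1}-1+\log y$ for $0<y\le1$, and $\psi(y)=0$ for $y\ge1$.
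This function is nonincreasing, and $\psi(y)\ge\frac12(1-y)_+^2$. Define
$\vartheta$, $\theta\in(0,1)$, $A$ and $p_*$ by
\begin{equation}\label{eq:exponent}
 \vartheta=\frac{4\omega\Lambda}\lambda,\qquad
 \psi(\theta)=\max\{2\vartheta,1\},\qquad
 A=\frac{6\sqrt\vartheta}\theta,\qquad
 \Bigl(\frac\theta2\Bigr)^{p_*-1}=\frac A{1+A}.
\end{equation}
Then $p_*>1$ depends only on $\vartheta$, and $p_*\to\infty$ as
$\vartheta\downarrow0$.

\begin{proposition}\label{prop:sobolev}
Under \eqref{eq:oscillation}, $\|u\|_{W^{2,p}(\Omega)}\le C$ for
$1<p<p_*$. The constant depends only on the data, $\lambda,\omega,p$ and
the modulus of continuity of $f_0$.
\end{proposition}

\begin{proof}
Fix $q\in(p,p_*)$. Let $v$ and $F$ be given by Lemma~\ref{lem:extension}
with $\kappa=1/(4nq)$, and choose a smooth domain $G$ with
$\Omega\Subset G\Subset\Omega'$. We replace $f_0$ by
$\max\{f_0,\lambda\}$ and extend it continuously with values in
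$[\lambda,\Lambda]$. Choose a smooth positive function $k$ with
$e^{-\omega/4}f_0\le k^n\le f_0$ in $\Omega'$. Then $F\ge k^n$ and
$F\ge\lambda$ in $\Omega'$.

For small $s>0$, put
\[
 F^{(s)}=\det((v_s)_{i\bar j}),\qquad\cT=\tfrac14\Delta v_s,\qquad
 I_s(K)=\int_G(\cT-K)_+.
\]
Since $v$ is bounded and subharmonic, $\int_G\cT\le C$. By (F2),
$F^{(s)}\ge(F^{1/n}*\chi_s)^n\ge\lambda$, and the middle term tends to $F$
in $L^1_{\mathrm{loc}}(\Omega')$. By (F1), $F^{(s)}\to F$ weakly. The
difference $F^{(s)}-(F^{1/n}*\chi_s)^n$ is thus nonnegative and tends
weakly to zero. Hence
\begin{equation}\label{eq:strong}
 F^{(s)}\longrightarrow F\quad\text{in }L^1(G).
\end{equation}
Below, $K$ is larger than a constant with the stated dependence, $s$ is
small in terms of $K$, and $o(1)$ refers to $s\downarrow0$ with $K$ fixed.

Let $h$ be the least nonnegative function in $W_0^{1,2}(G)$ with
$\frac14\Delta h\le K-\cT$. By the theory of the obstacle problem
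\cite[Chapters~II and~IV]{KS}, $h$ exists, belongs to $W^{2,r}(G)$ for all
finite $r$, and satisfies $\frac14\Delta h=K-\cT$ on the open set
$O=\{h>0\}$. Almost everywhere outside $O$, we have $D^2h=0$ and
$\cT\le K$. Take $\zeta\in C_c^\infty(G)$ with $0\le\zeta\le1$ and
$\zeta=1$ near $\bar\Omega$. By \eqref{eq:outside}, the function
$\zeta(\sup v-v_s)$ is a competitor for large $K$. Hence $O\Subset G$.
Integrating $\Delta h$, we get $\int_O(\cT-K)=0$. With $y=\cT/K$, it
follows that
\begin{equation}\label{eq:balance}
 |O|\le C/K,\qquad I_s(K)=K\int_O(1-y)_+.
\end{equation}

The function $w=v_s+h$ satisfies $\Delta w\le4K$ in $G$, with equality in
$O$. In particular it is smooth in $O$. We claim that
\begin{equation}\label{eq:det-w}
 (w_{i\bar j})>0,\qquad\det(w_{i\bar j})\ge e^{-\omega/2}f_0
 \qquad\text{in }O.
\end{equation}
For a positive Hermitian matrix $H$ of determinant one, write
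$\Delta_H=\frac1n\sum H^{i\bar j}\partial_i\partial_{\bar j}
=\sum_{l=1}^{2n}\partial_{e_l}^2$ with constant real vectors $e_l$. For
small $\tau>0$, set
\[
 \Delta_H^\tau w(z)=\tau^{-2}\sum_l
 \bigl(w(z+\tau e_l)+w(z-\tau e_l)-2w(z)\bigr).
\]
This function is continuous on $\bar O$ and superharmonic in $O$. On
$\partial O$ it is at least $\Delta_H^\tau v_s$, because $h$ is nonnegative
and vanishes there. As $\tau\downarrow0$, the latter function converges
uniformly to $\Delta_Hv_s\ge(F^{(s)})^{1/n}\ge k_s$. Let $\mathcal N$ be
the Newtonian potential of $\mathbf1_O$, so that
$-\Delta\mathcal N=\mathbf1_O$ and $0\le\mathcal N\le C|O|^{1/n}$. For $C$
depending on $\|\Delta k\|_{L^\infty}$, the function
$\Delta_H^\tau w-k_s+C\mathcal N$ is superharmonic in $O$. The minimum
principle gives, in the limit $\tau\downarrow0$,
\[
 \Delta_Hw\ge k_s-CK^{-1/n}\ge(e^{-\omega/2}f_0)^{1/n}\quad\text{in }O,
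\]
with $C$ independent of $H$. The infimum of $\Delta_Hw$ over $H$ equals
$\det(w_{i\bar j})^{1/n}$ where $(w_{i\bar j})>0$, and is nonpositive
elsewhere. This proves \eqref{eq:det-w}.

In $O$, let $x_1,\dots,x_n>0$ be the eigenvalues of $(w_{i\bar j})$
relative to $((v_s)_{i\bar j})$, and put $E=\sum_ix_i-n$. The cofactor
matrix of $((v_s)_{i\bar j})$ is divergence free, and $h$ has compact
support. Pairing this matrix with $(h_{i\bar j})$ therefore gives
\begin{equation}\label{eq:null}
 \int_OF^{(s)}E=0.
\end{equation}
Comparing traces, we see that $\max_ix_i\ge1/y$. Since $x-1-\log x$ is
nonnegative, and increasing for $x\ge1$, we obtain
\begin{equation}\label{eq:E}
 E\ge\psi(y)+\log\frac{\det(w_{i\bar j})}{F^{(s)}},\qquad
 E\ge\frac1y-n.
\end{equation}

We discard the set
\[
 Z=\bigl\{z\in\Omega:F^{(s)}>\min\{2,e^{\omega/2}\}f\bigr\}
 \cup\bigl\{0\le\rho\le K^{-1/(2\kappa)}\bigr\}.
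\]
Put $\mathcal E=K^{-q}+o(1)$. By \eqref{eq:strong} and \eqref{eq:outside},
\[
 \lambda|Z|\le\int_ZF^{(s)}\le CK^{-1/(4\kappa)}+o(1)\le C\mathcal E.
\]
Let $O'=O\setminus Z$. On $O'\cap\Omega$, the logarithm in \eqref{eq:E} is
at least $-2\omega$, so $F^{(s)}E\ge\lambda\psi(y)-4\Lambda\omega$. On
$O'\setminus\Omega$, \eqref{eq:outside} gives $y\le CK^{-1/2}$, and hence
$E\ge1/y-n\ge\psi(y)$. On $O\cap Z$ we use $E\ge-n$. Thus \eqref{eq:null}
yields
\begin{equation}\label{eq:reverse}
 \int_{O'}\psi(y)\le\vartheta|O'|+C\mathcal E.
\end{equation}

By the choice of $\theta$, \eqref{eq:reverse} implies
$|O'\cap\{y\le\theta\}|\le|O'|/2+C\mathcal E$. Therefore
$|O'|\le2|G\cap\{\cT>\theta K\}|+C\mathcal E$. Also
$(1-y)_+\le\sqrt\vartheta/2+\psi(y)/\sqrt\vartheta$. From
\eqref{eq:balance} and \eqref{eq:reverse}, we get
\[
 I_s(K)\le3\sqrt\vartheta\,K\,|G\cap\{\cT>\theta K\}|+CK\mathcal E
 \le A\bigl(I_s(\theta K/2)-I_s(K)\bigr)+CK\mathcal E.
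\]
Let $I(K)=\limsup_{s\downarrow0}I_s(K)\le C$. By \eqref{eq:exponent},
\[
 I(K)\le(\theta/2)^{p_*-1}I(\theta K/2)+CK^{1-q}
\]
for all large $K$. Since $q<p_*$, iteration gives $I(K)\le CK^{1-q}$.

Write the measure $\frac14\Delta v$ on $G$ as the sum of a density $\cT_0$
and a singular part $\sigma$. The mass of the positive part of a measure is
weakly lower semicontinuous, so
\[
 \sigma(G)+\int_G(\cT_0-K)_+\le I(K)\le CK^{1-q}.
\]
Hence $\sigma=0$ and $\|\cT_0\|_{L^p(G)}\le C$. As $\Omega\Subset G$, the
interior Calder\'on--Zygmund estimate \cite[Theorem~9.11]{GT}, applied to
$v_s$, gives $\|v\|_{W^{2,p}(\Omega)}\le C$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In this section, we assemble the preceding estimates, construct the
barriers, and give the two examples mentioned in the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:boundary} and~\ref{thm:sobolev}]
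Theorem~\ref{thm:boundary} follows from Lemma~\ref{lem:holder},
Proposition~\ref{prop:local} and \eqref{eq:gradient-modulus}. For
Theorem~\ref{thm:sobolev}(i), apply Proposition~\ref{prop:sobolev} with
$f_0=\lambda$ and $\omega=1+\log(\Lambda/\lambda)$, and take
$\varepsilon=(p_*-1)/2$. For (ii), choose $\omega=\omega_p$ so small that
$p_*>p$ in \eqref{eq:exponent}. If $f$ is continuous, we take $f_0=f$, and
the $C^{1,\beta}$ bounds follow by Sobolev embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
It suffices to verify \eqref{eq:barriers}. In case (a), let $\underline u$
and $\overline u$ solve \eqref{eq:dirichlet} with the constant densities
$\Lambda$ and $\lambda$. By \cite[Theorem~1.2]{HZ}, they belong to
$C^{2,1/2}(\bar\Omega)$ and have positive definite complex Hessians on
$\bar\Omega$. This is the only use of \cite{HZ}, and for smooth data
\cite{CKNS} suffices. In case (b), take a large and a small positive
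multiple of a strictly PSH defining function of class $C^{2,\alpha}$. In
case (c), $\underline u$ is a subsolution for the density $\lambda$, so
\cite[Theorem~1.1]{Guan} provides a strictly PSH solution
$\overline u\in C^\infty(\bar\Omega)$ with this density. In each case (F1)
gives $\underline u\le u\le\overline u$.
\end{proof}

To see that a logarithm is needed, let $\Omega=B_1$, $\rho=|z|^2-1$,
$z_0=(0,\dots,0,1)$ and $r=|z-z_0|$. Consider
\[
 u=\rho+\epsilon\,\rho\,y_n\,\phi(r),\qquad
 \phi(r)=\log(6/r)\quad\text{or}\quad\phi(r)=\log\log(6/r).
\]
The polynomial $\rho y_n$ vanishes to second order at $z_0$, and its
quadratic part $2(x_n-1)y_n$ is pluriharmonic. The complex Hessian of
$\rho y_n\phi(r)$ is therefore $O(r|\phi|+r|\phi'|+r^2|\phi''|)$. For small
$\epsilon>0$, the function $u$ solves \eqref{eq:dirichlet} with $\varphi=0$
and $1/2\le f\le2$, and $\sup_{\Omega\cap B_r(z_0)}|u-P_{z_0}|$ is
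comparable to $r^2\phi(r)$ for small $r$. The first choice of $\phi$ shows
that $N\ge1$ in \eqref{eq:main}. For the second choice, $f$ is continuous
on $\bar\Omega$ and $u\notin W^{2,\infty}(\Omega)$.

Finally, the constant in Proposition~\ref{prop:local} must depend on the
continuity of $u$. On $\{|z|<1,\ x_2>0\}\subset\mathbb C^2$, let
\[
 u_\epsilon=\sup_{s>0}\bigl\{s\log|z_1|^2-s\log s+s
 -x_2(1-s/\epsilon)_+\bigr\}.
\]
This is a continuous PSH function with
$|z_1|^2-x_2\le u_\epsilon\le|z_1|^2$. It lies between the fixed barriers
$|z_1|^2-2x_2+x_2^2$ and $|z_1|^2+x_2^2$. As a convex function of
$(\log|z_1|,x_2)$, its gradient takes values in a curve, so
$\MA(u_\epsilon)=0$. Its inward normal derivative on $\{x_2=0\}$ is
$-(1-|z_1|^2/\epsilon)_+$, and these functions are not equicontinuous as
$\epsilon\downarrow0$.

\end{document}
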